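\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{DEFINITION}
\newtheorem{example}[theorem]{EXAMPLE}
\newtheorem{remark}[theorem]{REMARK}

\def\CC{\mathbb C}
\def\FF{\mathbb F}
\def\PP{\mathbb P}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\bX{\mathbf X}
\def\bZ{\mathbf Z}
\def\bS{\mathbf \Sigma}
\def\cF{\mathcal F}
\def\cO{\mathcal O}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{On Quotients of Smooth Varieties by Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14A20, 14L30, 14E20, 57R18}

\keywords{Orbifold, global quotient, quotient singularity, monodromy, Frobenius}

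\begin{abstract}
Fulton asked whether every variety with quotient singularities is the quotient of a
smooth variety by a finite group. Geraschenko and Satriano showed that this is so for
quasi-projective torus quotients. We give positive answers that require no hypothesis on
the local groups or on the divisor class group. Over $\CC$, in dimension at most six, the
answer is yes for quasi-projective varieties with isolated singularities and for affine
varieties whose singular locus has dimension at most one. This covers all quasi-projective
surfaces and all affine threefolds. In positive characteristic the answer is yes for all
affine varieties with tame quotient singularities, in every dimension, and there the
orbifold itself is a global quotient.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Orbifolds are locally quotients of manifolds by finite groups, and one would like to know
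when a single finite group suffices. For quasitoric orbifolds this was decided by Poddar
and Sarkar \cite[Section 3]{PS}, who computed the orbifold fundamental group and the
universal orbifold cover. The outcome is often negative. Their example $\mathbf P(1,1,2)$
is simply connected and singular, so it is not of the form $[Y/G]$ with $Y$ smooth and $G$
finite. Its underlying space is nevertheless the quotient of $\PP^2$ by an involution.
The two statements are compatible because the involution fixes a line, which is invisible
in the underlying space.

The fundamental group is therefore no obstruction for the underlying space, and the
problem becomes a different one. It was posed by Fulton and appears as Question 1.1 in
\cite{GS}: \emph{if $X$ is a variety with tame quotient singularities over an algebraically
closed field, is $X=Y/G$ for a smooth variety $Y$ and a finite group $G$?}

Two weaker statements are known. Edidin, Hassett, Kresch and Vistoli \cite{EHKV} showed
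that in characteristic zero $X$ is the quotient of a smooth space by a linear algebraic
group. Kresch and Vistoli \cite{KV} showed that a quasi-projective $X$ is the image of a
smooth variety under a finite map, which need not be Galois. On the question itself,
Geraschenko and Satriano \cite{GS} proved that a quasi-projective $X$ is a quotient by a
finite \emph{abelian} group exactly when its local groups are abelian and its Weil divisors
generate all the local class groups. This includes projective simplicial toric varieties.
We know of no published general result beyond theirs, even for surfaces.

We answer the question affirmatively for three classes of varieties. The first consists
of the quasi-projective complex varieties of dimension at most six with isolated
singularities (Theorem \ref{isolated}). The second consists of the affine complex varieties
of dimension at most six whose singular locus has dimension at most one (Theorem
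\ref{affine}). Every quasi-projective surface with quotient singularities belongs to the
first class, and every affine threefold with quotient singularities to the second. The third
consists of all affine varieties in positive characteristic (Theorem \ref{charp}). For these
we obtain more: the orbifold is a global quotient in the strict sense of \cite{PS}.
This is false over $\CC$, see Example \ref{dan}. We do not settle Fulton's question in
general. Nothing is proved here for complex varieties of dimension seven or more, or for
projective varieties with nonisolated singularities.

In section \ref{defs} we fix terminology. In sections \ref{level} and \ref{isol} we
construct $Y$ from a family of hypersurfaces of even dimension over the orbifold. A point
of $Y$ is, generically, a basis of the mod $3$ middle cohomology of a member of the family.
The local groups act freely on such bases. The singular members cause branching, but as
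long as their singularities are simple the local monodromy is a Weyl group and $Y$ stays
smooth. Other singularities first appear in codimension seven, which explains the bound
on the dimension. Cutting down a projective bundle over the orbifold is the method of
\cite{KV}. Smooth Galois covers were obtained from generic projections by Moishezon and
Teicher \cite{MT}, and from level structures on curves by Looijenga \cite{Lo2} and by Boggi
and Pikaart \cite{BP}. The Weyl group cover of a versal deformation is due to Arnold
\cite{Ar} and Brieskorn \cite{Br}.

In section \ref{bundles} we show that an affine orbifold carries a vector bundle with
regular isotropy representations whose class is a multiple of an idempotent, and that this
bundle is unique up to multiples. It is an algebraic counterpart of the topological bundle
constructed by Pardon \cite{Pa}. The general position arguments are equivariant versions of
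those of Serre and Bass \cite{Ba}. In section \ref{aff} we use the uniqueness twice. Over
$\CC$ it makes the bundle flat along the singular locus. In characteristic $p$ it makes the
bundle invariant under Frobenius, and Lang's theorem \cite{La} then gives the cover. The
latter result is in the spirit of Achinger's theorem \cite{Ac} that connected affine schemes
in characteristic $p$ are $K(\pi,1)$ spaces.

Background on orbifolds may be found in \cite{ALR}, on algebraic stacks in \cite{Vi}, and
on hypersurface singularities in \cite{AGV} and \cite{Lo1}.

\section{Definitions and basic facts}\label{defs}

Let $k$ be an algebraically closed field. Varieties are irreducible and separated, and
points are closed points. A variety has \emph{tame quotient singularities} if it is
\'etale locally the quotient of a smooth variety by a finite group whose order is invertible
in $k$. We write $X^{\circ}$ for the smooth locus of $X$ and $\Sigma$ for the singular locus.

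By an \emph{orbifold} $\bX$ we mean a connected smooth separated Deligne--Mumford stack of
finite type over $k$, with trivial generic isotropy and with isotropy groups $G_x$ of order
invertible in $k$. Its underlying (coarse) space is assumed to be a variety and is denoted
by $X$, with projection $\pi:\bX\to X$. The fiber $V_x$ of a vector bundle $V$ on $\bX$ is a
representation of $G_x$. We use the following standard facts.

\begin{itemize}
\item[O1)] A variety $X$ with tame quotient singularities underlies an orbifold $\bX$, its
\emph{canonical orbifold}, for which $\pi$ is an isomorphism over $X^{\circ}$; see
\cite[Proposition 2.8]{Vi} and \cite{GS}.
\item[O2)] The orders of the groups $G_x$ are bounded, and $G_x$ acts faithfully on the fiber
of the tangent bundle $\mathcal T\bX$. Over $\CC$, a neighborhood of $x$ has the form
$[\Omega/G_x]$, where $\Omega$ is a ball on which $G_x$ acts linearly.
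\item[O3)] The functor $\pi_*$ is exact on quasi-coherent sheaves and preserves coherence
\cite[Lemma 2.3.4]{AV}. In particular, the stalk of $\pi_*V$ at $x$ maps onto the space of
invariants $V_x^{G_x}$.
\end{itemize}

\begin{defn}
An orbifold $\bX$ is a \emph{global quotient} if $\bX\cong[Y/G]$, and a variety $X$ is a
\emph{finite quotient} if $X\cong Y/G$, for some smooth variety $Y$ with an action of a finite
group $G$.
\end{defn}

It is harmless to allow $Y$ to be disconnected, since we may pass to a component and its
stabilizer. As $Y\to X$ is finite, $Y$ is affine, quasi-projective or projective whenever
$X$ is.

We also use two classical theorems. Minkowski's lemma says that a finite subgroup of
$\GL_b(\ZZ)$ injects into $\GL_b(\ZZ/3)$. The Riemann existence theorem
\cite[Expos\'e XII]{SGA} identifies the finite covering spaces of a complex scheme of finite
type with its finite \'etale covers. Applied on an \'etale atlas, it gives the same
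statement for Deligne--Mumford stacks.

\section{Level structures on hypersurfaces}\label{level}

In this section and the next, $k=\CC$. Fix an \emph{even} integer $r\ge4$ and an integer
$d\ge\max(55,r+1)$. Let $\cF$ be the vector space of forms of degree $d$ on $\CC^r$. A
nonzero form $f$ defines a hypersurface $Z_f\subset\PP^{r-1}$ of even dimension $r-2$. We
call $f$ \emph{smooth} if $Z_f$ is smooth, and denote by $\Delta\subset\cF$ the set of forms
that are not smooth.

\subsection{Simple singularities}

\begin{defn}
A nonzero form $f$ is \emph{mild} if all singular points of $Z_f$ are simple, that is, of type
$A$, $D$ or $E$, and the sum of their Milnor numbers is at most $6$. Smooth forms are mild.
\end{defn}

For distinct points $p_1,\dots,p_s\in\PP^{r-1}$ with $s\le7$, taking Taylor expansions in
affine charts gives a surjection
\begin{equation}\label{jets}
\cF\longrightarrow\bigoplus_{i=1}^s\cO_{p_i}/\mathfrak m_{p_i}^{8},
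\end{equation}
because $d\ge 8s-1$.

\begin{lemma}\label{codim}
The forms that are not mild lie in a closed $\GL_r$--invariant subset $B\subset\cF$ of
codimension at least $7$.
\end{lemma}

\begin{proof}
Put $m=r-1$, and let $J=\mathfrak m^2/\mathfrak m^8$ be the space of $7$--jets of singular
germs in $m$ variables. A germ of type $A_1,\dots,A_6$, $D_4$, $D_5$, $D_6$ or $E_6$ is
determined by its $7$--jet. By Arnold's classification (\cite{Ar}, \cite[Vol.~I, \S15]{AGV}),
the jets of one of these types, with Milnor number $\mu$, have codimension $\mu-1$ in $J$,
and the remaining jets form a set $J'$ of codimension $6$.

We recall the count. Hessians of corank $c$ have codimension $c(c+1)/2$, which is at least
$6$ for $c\ge3$. In corank one the type $A_\mu$ has codimension $\mu-1$. In corank two,
consider the cubic form on the kernel of the Hessian. If its roots are distinct the type
is $D_4$, in codimension $3$. A double root gives the series $D_\mu$, $\mu\ge5$, in
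codimension $\mu-1$. A triple root occurs in codimension $5$ and generically gives $E_6$.
The cubic form vanishes in codimension $7$.

Now require $f$ to be singular at $s\le7$ given points, with jets in sets of codimensions
$c_1,\dots,c_s$ in $J$. By \eqref{jets} this imposes $\sum(m+1+c_i)$ conditions. Letting
the points move, we obtain a set of forms of codimension at least $\sum(1+c_i)$.

If $f$ is not mild, then either it has a jet in $J'$, or it has $s\le7$ singular points of the
listed types with $\sum\mu_i\ge7$. In both cases $\sum(1+c_i)\ge7$, and there are finitely
many combinations of types. Let $B$ be the closure of the set of forms that are not mild.
\end{proof}

\subsection{The level three cover}

For smooth $f$ the group $\Lambda_f=H^{r-2}(Z_f;\ZZ)$ is free abelian, of a rank $b$ that
does not depend on $f$. Put $\Gamma=\GL_b(\ZZ/3)$. For any family of smooth forms, the
ordered bases of the spaces $\Lambda_f/3\Lambda_f$ form a principal $\Gamma$--covering of the
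parameter space. We call it the \emph{covering of bases}. Let
$\widetilde{\cF}\to\cF$ be the normalization of $\cF$ in the covering of bases of
$\cF-\Delta$.

\begin{lemma}\label{weyl}
$\widetilde{\cF}$ is smooth at every point lying over a mild form.
\end{lemma}

\begin{proof}
Let $f$ be mild, with singular points $p_1,\dots,p_s$. Let $W_i$ be the Weyl group of the
type of $p_i$, and $\mathfrak h_i$ its complex reflection representation. We use the
following results (\cite{Ar}, \cite{Br}, \cite[Vol.~II, \S3]{AGV}). The base of the
miniversal deformation of $(Z_f,p_i)$ is the germ of $\mathfrak h_i/W_i$ at the origin, and
the discriminant is the image of the reflection hyperplanes. Since the dimension $r-2$ is
even, the Milnor lattice $Q_i$ is the root lattice, up to the sign of the intersection form.
The monodromy acts on $Q_i$ through the covering group $W_i$, by its standard representation.

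Put $W=\prod W_i$ and $\mathfrak h=\bigoplus\mathfrak h_i$. Versality gives a map from a
neighborhood of $f$ in $\cF$ to $\mathfrak h/W$. Its differential at $f$ is the natural map
from $\cF$ to the sum of the Tjurina algebras of the points $p_i$. This is onto by
\eqref{jets}. Hence $f$ has a neighborhood
\[
\mathcal N\cong(D/W)\times D',
\]
where $D\subset\mathfrak h$ is a $W$--invariant ball and $D'$ is a ball, in which $\Delta$ is
the image of the reflection hyperplanes. Let $D^*$ be the complement of these hyperplanes in
$D$. Then $D^*\times D'\to\mathcal N-\Delta$ is a Galois covering with group $W$.

The group $\pi_1(D^*\times D')$ is generated by loops around the hyperplanes. Each of them
maps to the square of a loop around a smooth point of $\Delta$, where the hypersurface has a
single node. In even dimension the Picard--Lefschetz transformation is a reflection, so its
square is the identity. Therefore, for $f'\in\mathcal N-\Delta$, the monodromy of
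$\mathcal N-\Delta$ on $\Lambda_{f'}$ factors through $W$.

This action of $W$ is faithful. Indeed, the inclusions of the disjoint Milnor fibers give an
equivariant map
\[
\bigoplus Q_i\longrightarrow H_{r-2}(Z_{f'};\ZZ)\cong\Lambda_{f'}
\]
that preserves intersection numbers. It is injective because the form on $\bigoplus Q_i$ is
definite. By Minkowski's lemma $W$ also acts faithfully on $\Lambda_{f'}/3\Lambda_{f'}$, and
hence freely on its bases.

So the covering of bases over $\mathcal N-\Delta$ is a disjoint union of copies of
$D^*\times D'$. The normalization of $\mathcal N$ in it is a disjoint union of copies of
$D\times D'$, which is smooth.
\end{proof}

\begin{lemma}\label{free}
Let $H\subset\GL_r(\CC)$ be a finite group containing no scalar matrix other than the
identity, and let $f$ be a smooth $H$--invariant form. Then $H$ acts freely on the set of
bases of $\Lambda_f/3\Lambda_f$.
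\end{lemma}

\begin{proof}
Suppose $h\in H$ fixes a basis. By Minkowski's lemma $h$ acts trivially on $\Lambda_f$, and
hence on the space of holomorphic forms of top degree on $Z_f$. The canonical bundle of
$Z_f$ is $\cO(d-r)$, which is very ample. So $h$ fixes $Z_f$ pointwise. Since $Z_f$ is
irreducible and spans $\PP^{r-1}$, the matrix $h$ is scalar. Thus $h=1$.
\end{proof}

\section{Isolated singularities}\label{isol}

We first reduce Fulton's question to the existence of suitable families of forms. If $E$
is a vector bundle on $\bX$ and $L$ is a line bundle on $X$, a section $a$ of
$\Sym^dE^*\otimes\pi^*L$ determines at each point a $G_x$--invariant form $a(x)$ on $E_x$, up to
a nonzero scalar.

\begin{prop}\label{crit}
Let $X$ be a complex variety of dimension $n\le6$ with quotient singularities, and $\bX$ its
canonical orbifold. Let $E$ be a vector bundle on $\bX$ of even rank $r\ge4$, such that no
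nontrivial element of any $G_x$ acts on $E_x$ by a scalar. Let $L$ be a line bundle on $X$ and
let $d\ge\max(55,r+1)$. Suppose that $A$ is a finite dimensional affine space of sections of
$\Sym^dE^*\otimes\pi^*L$ with the following properties.
\begin{itemize}
\item[(a)] For every $x\in X^{\circ}$, evaluation maps $A$ onto the fiber at $x$.
\item[(b)] For general $a\in A$, the form $a(x)$ is smooth at every $x\in\Sigma$.
\end{itemize}
Then $X$ is a finite quotient.
\end{prop}

\begin{proof}
Trivialize $E$ and $L$ on an open set $U\subset X^{\circ}$. Evaluation becomes a map
\begin{equation}\label{ev}
U\times A\longrightarrow\cF,\qquad (x,a)\mapsto a(x),
\end{equation}
which is a submersion by (a). Since $B$ is $\GL_r$--invariant, the condition $a(x)\in B$ does
not depend on the trivializations. By Lemma \ref{codim} it defines a closed subset of
$X^{\circ}\times A$ of dimension at most $n+\dim A-7<\dim A$. Hence there is a nonempty
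Zariski open set $A'\subset A$ such that $a(x)$ is mild for all $x\in X^{\circ}$ and $a\in A'$.

The pairs $(x,a)$ with $a(x)$ smooth form a dense open subset of $X^{\circ}\times A'$. Let
$\mathcal Y$ be the normalization of $X^{\circ}\times A'$ in the covering of bases of this
subset. The pullback of $\widetilde{\cF}$ to $U\times A'$ under the submersion \eqref{ev} is
smooth by Lemma \ref{weyl}. It is finite over $U\times A'$ and contains the covering of bases
as a dense open set. It therefore coincides with $\mathcal Y$ over $U\times A'$. Thus
$\mathcal Y$ is smooth.

By generic smoothness, for general $a\in A'$ the fiber $\mathcal Y_a$ is smooth of pure
dimension $n$. Fix such an $a$, general enough that the conclusion of (b) holds and that the
open set
\[
U_a=\{x\in X^{\circ}: a(x)\text{ is smooth}\}
\]
is nonempty. Let $Y$ be the normalization of $X$ in the covering of bases of $U_a$. Then
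$\Gamma$ acts on $Y$, and $Y/\Gamma=X$ because $X$ is normal. It remains to show that $Y$ is
smooth.

The scheme $\mathcal Y_a$ is smooth and finite over $X^{\circ}$. Each of its components
dominates $X^{\circ}$, and over $U_a$ it is the covering of bases. So it is the part of $Y$
lying over $X^{\circ}$.

Now let $x\in\Sigma$, and take a chart $[\Omega/G_x]$ as in O2). The section $a$ gives a
$G_x$--equivariant family of hypersurfaces over $\Omega$. Since $a(x)$ is smooth, we may shrink
$\Omega$ so that all of them are smooth. Their covering of bases is $\Omega\times S$, where $S$
is the set of bases for the form $a(x)$. The group $G_x$ acts diagonally, and it acts freely
on $S$ by Lemma \ref{free}. Hence $(\Omega\times S)/G_x$ is a complex manifold. It is finite
over $\Omega/G_x$, and over the smooth locus of $\Omega/G_x$ it is the covering of bases. So it
is the part of $Y$ lying over $\Omega/G_x$.
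\end{proof}

\begin{theorem}\label{isolated}
Let $X$ be a quasi-projective complex variety of dimension at most six with isolated quotient
singularities. Then $X$ is the quotient of a smooth quasi-projective variety by a finite
group.
\end{theorem}

\begin{proof}
Let $E=\mathcal T\bX\oplus\cO^{\,j}$, where $j\ge1$ is chosen so that the rank $r$ is even and
at least $4$. Each $E_x$ is a faithful representation with a trivial summand, so only the
identity acts by a scalar. Choose $d\ge\max(55,r+1)$ divisible by all the orders $|G_x|$.

The sheaf $\pi_*\Sym^dE^*$ is coherent. Since $X$ is quasi-projective, there is a line bundle
$L$ such that $\pi_*\Sym^dE^*\otimes L$ is generated by a finite dimensional vector space $A$ of
sections. By O3), $A$ maps onto $(\Sym^dE_x^*)^{G_x}\otimes L_x$ for every $x$. This gives
condition (a) of Proposition \ref{crit}.

Let $x\in\Sigma$ and $0\ne v\in E_x$. Choose a linear form $\ell$ that does not vanish at any
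point of the orbit $G_xv$. Then
\[
\Big(\prod_{g\in G_x}g\ell\Big)^{d/|G_x|}
\]
is an invariant form of degree $d$ that does not vanish at $v$. So the invariant forms have no
base point, and by Bertini's theorem a general one is smooth. As $\Sigma$ is finite, condition
(b) follows.
\end{proof}

\begin{remark}
A normal surface has isolated singularities, so the theorem applies to every quasi-projective
surface with quotient singularities. In general the group cannot be taken to be abelian, even
when all local groups are abelian, by the example $\PP^2/A_5$ of \cite{GS}. The hypothesis
$n\le6$ is used only to avoid the set $B$. We do not know whether it can be removed.
\end{remark}

\section{Vector bundles on affine orbifolds}\label{bundles}

In this section $k$ has any characteristic, and $\bX$ is an orbifold of dimension $n\ge1$
whose underlying variety $X$ is affine. Let $\bZ\subset\bX$ be a reduced closed substack,
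possibly $\bX$ itself, with image $Z\subset X$. We write $mV$ for the direct sum of $m$ copies
of a bundle $V$.

By O3), taking global sections is exact on quasi-coherent sheaves on $\bX$ and on $\bZ$. This
has three consequences.
\begin{itemize}
\item Short exact sequences of vector bundles on $\bZ$ split.
\item A section over $\bZ$ of a vector bundle on $\bX$ extends to $\bX$.
\item A vector bundle $V$ on $\bZ$ has a finite dimensional space of sections that maps onto
$V_x^{G_x}$ for every $x\in Z$. We call such a space \emph{generating}.
\end{itemize}
For the last one, take the span of a finite set of generators of the $\cO(X)$--module of
sections.

\subsection{General position}

Let $K(\bZ)$ be the Grothendieck ring of vector bundles on $\bZ$ under direct sum, tensored
with $\QQ$. Thus $[V]=[V']$ if and only if $mV\oplus C\cong mV'\oplus C$ for some $m>0$ and
some bundle $C$.

For $\xi\in K(\bZ)$ and $x\in Z$, let $\chi_x(\xi):G_x\to\CC$ be the character of the fiber. In
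positive characteristic we use Brauer characters. The map $\chi_x$ is a ring homomorphism.
Since $|G_x|$ is invertible in $k$, representations of $G_x$ are semisimple and are determined
by their characters.

\begin{lemma}\label{nilp}
If $\chi_x(\xi)=0$ for all $x\in Z$, then $\xi$ is nilpotent.
\end{lemma}

\begin{proof}
After multiplying by an integer, $\xi=[V]-[V']$ with $V_x\cong V'_x$ for all $x$. An
isomorphism at $x$ lifts to a homomorphism $V\to V'$, which is invertible near $x$. So there
are homomorphisms $\varphi_1,\dots,\varphi_m:V\to V'$ such that at each point at least one of
them is invertible. Regard each $\varphi_i$ as a complex with two terms. The tensor product of
these $m$ complexes is exact, hence split. The alternating sum of its terms is $\pm\xi^m$, so
$\xi^m=0$.
\end{proof}

\begin{lemma}\label{gen}
Let $V$ and $C$ be vector bundles on $\bZ$. Suppose that for every $x\in Z$, each irreducible
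representation of $G_x$ occurs at least $n$ more times in $V_x$ than in $C_x$. Then a general
element of a generating space $A\subset\Hom(C,V)$ is injective on all fibers.
\end{lemma}

\begin{proof}
For each $x$, the space $A$ maps onto $\Hom_{G_x}(C_x,V_x)$. This is a sum of spaces
$\Hom(k^c,k^v)$ with $v\ge c+n$. In each of them the maps that are not injective have
codimension at least $v-c+1\ge n+1$. So the pairs $(x,a)$ for which $a$ is not injective at $x$
form a closed subset of $Z\times A$ of dimension less than $\dim A$. It cannot dominate $A$.
\end{proof}

\begin{lemma}\label{cancel}
Let $V$ and $V'$ be vector bundles on $\bZ$ with $[V]=[V']$. Suppose that every irreducible
representation of $G_x$ occurs in $V_x$, for every $x\in Z$. Then $mV\cong mV'$ for some $m>0$.
\end{lemma}

\begin{proof}
After passing to multiples, $V\oplus C\cong V'\oplus C$. Repeated substitution gives
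$mV\oplus C\cong mV'\oplus C$ for all $m$. Call this bundle $M$. It has two embeddings
$i,i':C\to M$, with quotients $mV$ and $mV'$.

Take $m$ at least $n$ plus the largest rank of $C$. A generating space in $\Hom(C,M)$ maps onto
generating spaces in $\Hom(C,mV)$ and in $\Hom(C,mV')$. By Lemma \ref{gen} there is a map
$j:C\to M$ whose composites with both quotient maps are injective on all fibers. Splitting the
resulting exact sequences, we obtain
\[
M/iC\;\cong\; C\oplus M/(iC+jC)\;\cong\; M/jC .
\]
The same holds with $i'$ in place of $i$. Hence $mV\cong M/jC\cong mV'$.
\end{proof}

\subsection{Regular bundles}

\begin{defn}
A vector bundle $V$ on $\bZ$ of constant rank $s>0$ is \emph{regular} if every fiber $V_x$ is a
multiple of the regular representation of $G_x$ and $[V]/s$ is an idempotent of $K(\bZ)$.
\end{defn}

Multiples and restrictions of regular bundles are regular. Let $\delta_x$ be the function on
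$G_x$ that equals $1$ at the identity and $0$ elsewhere. The condition on the fibers says that
$\chi_x([V]/s)=\delta_x$.

\begin{prop}\label{reg}
\begin{enumerate}
\item There is a regular bundle on $\bX$.
\item If $V$ and $V'$ are regular bundles on $\bZ$, then $mV\cong m'V'$ for some positive
integers $m$ and $m'$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Consider the numbers $\chi_x([\mathcal T\bX])(g)$, for $x\in X$ and $1\ne g\in G_x$. By O2)
there are finitely many of them, and each is a sum of $n$ roots of unity that are not all
equal to $1$. So none of them equals $n$. Let $P\in\QQ[t]$ be the product of their minimal
polynomials. Then $P(n)\ne0$, and the class
\[
\xi=P([\mathcal T\bX])/P(n)
\]
satisfies $\chi_x(\xi)=\delta_x$ for all $x$. By Lemma \ref{nilp}, $\xi^2-\xi$ is nilpotent.
Idempotents lift modulo nilpotent ideals, so there is an idempotent $\varepsilon\in K(\bX)$ with
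$\varepsilon-\xi$ nilpotent. It follows that $\chi_x(\varepsilon)=\delta_x$.

Choose an integer $N$ with $N\ge n|G_x|$ for all $x$, and such that $N\varepsilon=[V]-[C]$ for
vector bundles $V$ and $C$. An irreducible representation $\rho$ of $G_x$ occurs
$N\dim\rho/|G_x|\ge n$ more times in $V_x$ than in $C_x$. By Lemma \ref{gen}, $C$ embeds in $V$
as a subbundle. The quotient has rank $N$ and class $N\varepsilon$, so it is regular.

(2) Let the ranks be $s$ and $s'$. The idempotents $e=[V]/s$ and $e'=[V']/s'$ have the same
characters, so $e-e'$ is nilpotent by Lemma \ref{nilp}. But $(e-e')^3=e-e'$, and therefore
$e=e'$. Now apply Lemma \ref{cancel} to $s'V$ and $sV'$.
\end{proof}

\section{Affine varieties}\label{aff}

\subsection{The complex case}

Let $X$ be an affine complex variety with quotient singularities, and $\bX$ its canonical
orbifold. Let $\bS\subset\bX$ be the reduced closed substack lying over $\Sigma$.

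\begin{lemma}\label{curve}
If $\dim\Sigma\le1$, there is a principal covering $q:\Sigma'\to\bS$ with finite group, such
that each $G_x$ acts freely on the fiber over $x$.
\end{lemma}

\begin{proof}
Let $D$ be a common multiple of the orders $|G_x|$. It suffices to construct a covering of $\bS$
of degree $D$ whose fibers are free $G_x$--sets. The orderings of its fibers then form the
required principal covering, with the symmetric group $S_D$. By the Riemann existence theorem
we may work in the classical topology.

Choose a finite set $\Sigma_0\subset\Sigma$ that meets every irreducible component, such that
$\Sigma-\Sigma_0$ is a smooth curve over which $\bS$ is a gerbe. Since $\Sigma$ is affine, none
of its one dimensional components is compact. Hence $\Sigma$ is obtained from a small closed
neighborhood of $\Sigma_0$ by attaching finitely many bands and then adding open collars along
the boundary. No discs have to be attached.

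Near $x\in\Sigma_0$ we have $\bS=[\widetilde\Sigma_x/G_x]$, where $\widetilde\Sigma_x$ is the
preimage of $\Sigma$ in a chart. Here take the covering that consists of $D/|G_x|$ copies of
$\widetilde\Sigma_x$.

A band is contractible, so over it $\bS$ is the product of the band with $[\mathrm{pt}/H]$ for
some finite group $H$. Coverings of this product correspond to $H$--sets. At the two ends of
the band we are given free $H$--sets with $D$ elements. These are isomorphic, so the covering
extends over the band. Finally it extends over the collars by homotopy invariance. The fibers
remain free throughout.
\end{proof}

\begin{theorem}\label{affine}
Let $X$ be an affine complex variety of dimension at most six with quotient singularities. If
its singular locus has dimension at most one, then $X$ is the quotient of a smooth affine
variety by a finite group. In particular this holds for every affine threefold with quotient
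singularities.
\end{theorem}

\begin{proof}
We may assume that $\Sigma$ is nonempty. Let $q:\Sigma'\to\bS$ be as in Lemma \ref{curve}, of
degree $s$, and put $V=q_*\cO_{\Sigma'}$. The fibers of $V$ are permutation representations of
free $G_x$--sets. Since $q$ is principal, $V\otimes V\cong sV$. So $V$ is regular.

By Proposition \ref{reg} there is a regular bundle $E$ on $\bX$ with $E|_{\bS}\cong mV$ for some
$m>0$. Passing to a multiple, we may assume that its rank $r$ is even and at least $4$. No
nontrivial element of $G_x$ acts by a scalar on $E_x$, since $E_x$ is a multiple of the regular
representation.

Fix $d\ge\max(55,r+1)$. The bundle $V$ is a sheaf of finite \'etale algebras, and we define a
form on $mV$ by
\[
(v_1,\dots,v_m)\longmapsto\sum_{i=1}^m\operatorname{tr}(v_i^d).
\]
In a local trivialization of $q$ this is the Fermat form in $r$ variables, so it is smooth at
every point of $\bS$. Extend it to a section $a_0$ of $\Sym^dE^*$ over $\bX$.

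The sections of $\Sym^dE^*$ that vanish on $\bS$ form a finitely generated $\cO(X)$--module, and
they generate $\Sym^dE^*$ over $X^{\circ}$. Let $A_0$ be the span of a finite set of generators
of this module. The affine space $A=a_0+A_0$ satisfies both conditions of Proposition
\ref{crit}, with $L$ trivial. This proves the first assertion. The second follows because the
singular locus of a normal threefold has dimension at most one.
\end{proof}

\subsection{Positive characteristic}

Here no branching is needed, and there is no restriction on the dimension or on the singular
locus.

\begin{theorem}\label{charp}
Let $k$ be algebraically closed of characteristic $p>0$. Every orbifold over $k$ with affine
underlying variety is a global quotient. Consequently, every affine variety $X$ over $k$ with
tame quotient singularities is the quotient of a smooth affine variety by a finite group, which
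acts freely over $X^{\circ}$.
\end{theorem}

\begin{proof}
Let $E$ be a regular bundle on $\bX$, and let $F$ be the absolute Frobenius. Pullback by $F$
commutes with sums and tensor products, so it induces a ring endomorphism of $K(\bX)$. The fiber
of $F^*E$ at $x$ is obtained from the representation $E_x$ by raising its matrix entries to the
$p$th power. The regular representation is defined over $\FF_p$, so it is unchanged by this
operation. Thus $F^*E$ is regular, of the same rank as $E$. By Proposition \ref{reg}, after
replacing $E$ by a multiple there is an isomorphism
\[
\varphi:F^*E\longrightarrow E .
\]

Let $r$ be the rank of $E$. In the frame bundle of $E$, let $Y$ be the closed substack of frames
$(e_1,\dots,e_r)$ with $\varphi(F^*e_i)=e_i$ for all $i$; compare \cite[Proposition 4.1.1]{Ka}.
The group $\GL_r(\FF_p)$ acts on $Y$ by change of frame.

On an \'etale chart where $E$ is trivial, $\varphi$ is given by an invertible matrix $\Phi$. There
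$Y$ is defined by the equation
\[
g\,(g^{(p)})^{-1}=\Phi,\qquad g\in\GL_r,
\]
where $g^{(p)}$ is the matrix of $p$th powers of the entries of $g$. By Lang's theorem \cite{La},
the map $g\mapsto g(g^{(p)})^{-1}$ from $\GL_r$ to itself is a finite \'etale principal covering
with group $\GL_r(\FF_p)$. Hence so is $Y\to\bX$. In particular $Y$ is smooth and
\[
\bX\cong[Y/\GL_r(\FF_p)].
\]

Each $G_x$ acts faithfully on $E_x$, and so freely on its frames. Therefore $Y$ has trivial
isotropy groups, and it is an algebraic space. It is proper and quasi-finite over $X$, so it is
an affine scheme. Passing to a component of $Y$ proves the first assertion. For the second, take
$\bX$ to be the canonical orbifold of $X$.
\end{proof}

\begin{example}\label{dan}
Let $X$ be the affine surface $xy=z^2(z-1)$, in characteristic different from $2$. Its only
singular point is a node at the origin.

Over $\CC$, the open set $\{x\ne0\}$ is isomorphic to $\CC^*\times\CC$, and its fundamental group
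maps onto $\pi_1(X^{\circ})$. The generator bounds a disc in the line
$\{y=0,\ z=1\}\subset X^{\circ}$. So $X^{\circ}$ is simply connected, and hence so is the canonical
orbifold $\bX$. As with $\mathbf P(1,1,2)$, it follows that $\bX$ is not a global quotient.

Thus the covers in Theorems \ref{isolated} and \ref{affine} must in general be branched along a
divisor. In every odd characteristic, on the other hand, the orbifold defined by the same equation
is a global quotient by Theorem \ref{charp}.
\end{example}

\end{document}
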